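\documentclass[12pt]{article}
\usepackage{times}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\p{\partial}
\def\ve{\varepsilon}
\def\f{\frac}
\def\la{\lambda}
\def\al{\alpha}
\def\be{\beta}
\def\g{\gamma}
\def\si{\sigma}
\def\dl{\delta}
\def\o{\omega}
\def\vt{\vartheta}
\def\D{\mathsf D}
\def\E{\mathcal E}
\def\K{\mathcal K}
\def\N{\mathcal N}
\def\pt{\mathfrak p}
\def\bu{\mathbf u}
\def\head#1{\vskip 0.5 true cm\centerline{\bf #1}\vskip 0.3 true cm}
\def\qed{\hfill$\square$\vskip 0.2 true cm}

\begin{document}

\title{Necessity of the null condition for 3-D variational wave systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}
\vskip 0.3 true cm

We study quasilinear systems $\sum_{i,j=0}^3g^{ij}(\p u)\p^2_{ij}u=0$ in three space dimensions, where $u$ has any number of components. For every variational system with linear part $\square$, we prove that the null condition is necessary, as well as sufficient, for the global existence of solutions with small rapidly decreasing data. If it fails, the data with finite lifespan are dense in the Schwartz space, and the almost global lifespan $\exp(c/\ve)$ is sharp. This follows from a blowup theorem for symmetric systems whose linear part may be anisotropic and may have several speeds. Whenever the fastest wave, simple or multiple, is genuinely nonlinear in a suitable sense, there are smooth data of size $\ve$ in any prescribed weighted Sobolev norm whose solutions break down by the time $\exp((1+o(1))/\ve)$. No spatial symmetry and no reduction to a scalar equation is assumed. In particular, the theorem applies to hyperelastic crystals.

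\head{\S 1. Introduction and main results}

This paper deals with the following Cauchy problem for a function $u:[0,\infty)\times\R^3\to\R^m$:
\begin{equation}
\left\{
\begin{aligned}
&\mathcal P(u)\equiv\sum_{i,j=0}^3g^{ij}(\p u)\p^2_{ij}u=0,\\
&(u(0,x),\p_tu(0,x))=(u_0(x),u_1(x)).
\end{aligned}
\right.\tag{1.1}
\end{equation}
Here $x_0=t$ and $\p=(\p_0,\dots,\p_3)$. The $g^{ij}$ are real $m\times m$ matrices, smooth on $\R^{4m}$, with $(g^{ij})^T=g^{ji}$. We write
$$g^{ij}(\p u)=c^{ij}+e^{ij}(\p u)+O(|\p u|^2)\eqno{(1.2)}$$
with $e^{ij}$ linear, and assume
$$c^{00}=-I,\qquad c^{0\al}=0,\qquad \sum_{\al,\be=1}^3p_\al\cdot c^{\al\be}p_\be>0\quad\text{for }0\ne(p_1,p_2,p_3)\in\R^{3m}.\eqno{(1.3)}$$
The system is {\it variational} if it is the Euler--Lagrange system of a smooth Lagrangian $\mathcal L(\p u)$, that is, $g^{ij}=-\p^2\mathcal L/\p(\p_iu)\p(\p_ju)$. We then denote by $\mathcal L_3$ the cubic part of $\mathcal L$. The system has a {\it single speed} if $c^{\al\be}=\dl_{\al\be}I$, so that its linear part is $-\square=-\p_t^2+\Delta$. In that case the {\it null condition} reads
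$$\sum_{i,j=0}^3e^{ij}(\hat\o\otimes h)\hat\o_i\hat\o_j=0\qquad\text{for all }\hat\o=(-1,\o),\ \o\in\mathbb S^2,\ h\in\R^m.\eqno{(1.4)}$$
For a variational system it is equivalent to $\mathcal L_3(\hat\o\otimes h)\equiv0$.

If $m=1$, then (1.4) separates global existence from blowup. Its sufficiency is due to Christodoulou \cite{C1} and Klainerman \cite{K}. Blowup in its absence goes back to John \cite{J2}, and was established in general by Alinhac \cite{A2}; see also \cite{C2,Sp1}. Ding, Liu and Yin \cite{DLY}, building on \cite{L,DWY}, carried this dichotomy over to scalar equations with coefficients $g^{ij}(u,\p u)$.

If $m\ge2$ and (1.4) holds, small solutions are still global; see \cite{ST} for symmetric systems, and \cite{Ag,Si2} for isotropic elasticity.

If $m\ge2$ and (1.4) fails, blowup need not occur. An example is the non-variational system $\square u^1=0$, $\square u^2=\p_tu^1\p_t^2u^2$. The weak null condition of \cite{LR} addresses phenomena of this kind; see \cite{Ke,Ka}. The known blowup theorems for systems use additional structure: one space dimension \cite{J1}, radial or plane symmetry \cite{J3,ACY}, the signs in the Euler equations \cite{Si1}, or a scalar wave equation which governs the singular part of the solution \cite{C2,Sp2,LS,BSV,ASY}. Alinhac \cite{A1} constructed singular solutions of general systems, but these are local and do not arise from small data. A general system (1.1) has none of these structures. Moreover, in the single speed case its $m$ outgoing characteristic speeds coincide at $\p u=0$, and are separated only by the decaying amplitude of the wave. So one is led to ask whether the scalar dichotomy survives for the systems that come from an action principle. We show that it does.

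The data will be measured by the norms
$$\|(u_0,u_1)\|_N=\sum_{|\g|\le N}\|\langle x\rangle^N\nabla^\g(u_0,u_1)\|_{L^2},$$
which define the topology of the Schwartz space $\mathcal S$. The lifespan $T(u_0,u_1)$ is the supremum of the times $T$ such that (1.1) has a $C^2$ solution on $[0,T]\times\R^3$.

\vskip 0.2 true cm
{\bf Theorem 1.1.} {\it Let (1.1) be a variational system with a single speed and any number of components. The following are equivalent.

(i) The null condition (1.4) holds.

(ii) There are $N$ and $\ve_0>0$ such that all data in $\mathcal S$ with $\|(u_0,u_1)\|_N\le\ve_0$ give global smooth solutions.

(iii) For each $(u_0,u_1)\in\mathcal S$, the data $(\ve u_0,\ve u_1)$ give a global smooth solution for all sufficiently small $\ve>0$.

\noindent If (1.4) fails, then the data with finite lifespan are dense in $\mathcal S$, and for each $N\ge8$ and all small $\ve>0$,}
$$\f1{C_N\ve}\le\ln\,\inf\big\{T(u_0,u_1):(u_0,u_1)\in C_0^\infty,\ \|(u_0,u_1)\|_N\le\ve\big\}\le\f{C_N}{\ve}.\eqno{(1.5)}$$

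The blowup part of Theorem 1.1 is a special case of a result for general linear parts. For $\xi\in\R^3\setminus\{0\}$, let $\la(\xi)^2$, with $\la(\xi)>0$, be the largest eigenvalue of $\mathcal A(\xi)=\sum c^{\al\be}\xi_\al\xi_\be$. Let $\K(\xi)$ be its eigenspace and $\Pi(\xi)$ the orthogonal projection onto $\K(\xi)$. We call $\xi$ {\it regular} if $\dim\K$ is constant near $\xi$. Regular points form a dense open set, on which $\la$ and $\Pi$ are smooth. Put $\zeta=(-\la(\xi),\xi)$ and define the symmetric matrix
$$Q(\xi,h)=\sum_{i,j=0}^3e^{ij}(\zeta\otimes h)\zeta_i\zeta_j.$$
Our genuine nonlinearity condition for the fastest wave is the following.

\vskip 0.2 true cm
{\bf (G)} {\it On some nonempty open set of regular points there is a smooth $h(\xi)\in\K(\xi)\setminus\{0\}$ such that $h$ is an eigenvector of $\Pi Q(\xi,h)|_{\K(\xi)}$, and its eigenvalue is positive, simple, and the largest one.}
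\vskip 0.2 true cm

When $\dim\K=1$, this is Lax's condition $h\cdot Q(\xi,h)h\ne0$.

\vskip 0.2 true cm
{\bf Theorem 1.2.} {\it Assume (1.2), (1.3) and (G).

(a) For each $N$ and all small $\ve>0$ there are data $(u_0,u_1)\in C_0^\infty$ with $\|(u_0,u_1)\|_N\le C_N\ve$, and a point $(T_\ve,x_\ve)$ with $\ve\ln T_\ve\to1$ as $\ve\to0$, such that the following holds. In a domain of determinacy with vertex $(T_\ve,x_\ve)$, problem (1.1) has a smooth solution which satisfies
$$|\p u|\le\f{C_N\ve}{1+t},\qquad\lim_{t\to T_\ve-}|\p^2u(t,x_\ve)|=\infty.$$
In particular, $T(u_0,u_1)\le T_\ve$.

(b) The pairs $(u_0,u_1)\in\mathcal S$ such that $T(\ve u_0,\ve u_1)<\infty$ for every rational $\ve>0$ are dense in $\mathcal S$.

For a variational system, (G) holds as soon as $\mathcal L_3(\zeta\otimes h)\ne0$ for some regular $\xi$ and some $h\in\K(\xi)$.}

\vskip 0.2 true cm
{\bf Remark 1.1.} {\it Let $\mathcal L=\f12|\p_tu|^2-\Sigma(\nabla u)$ describe a stress-free hyperelastic solid whose stiffness is positive definite on symmetric matrices. Adding to $\Sigma$ a small multiple of the null Lagrangian $({\rm div}\,u)^2-{\rm tr}(\nabla u)^2$ gives (1.3) and leaves the equations unchanged. Hence arbitrarily small localized disturbances break down whenever the cubic part of $\Sigma$ is nonzero at $\xi\otimes h$ for some regular $\xi$ and $h\in\K(\xi)$. For isotropic solids this is John's result \cite{J3}, which uses radial solutions. Theorem 1.2 needs no material symmetry.}

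\vskip 0.2 true cm
{\bf Remark 1.2.} {\it Under (G), the asymptotic system of (1.1) has small solutions that blow up in finite time; see (3.8). Thus, for variational systems with a single speed, the weak null condition, the null condition and small data global existence are all equivalent.}

\vskip 0.2 true cm
{\bf Remark 1.3.} {\it The results of \cite{A2,C2,Sp1} for one equation give blowup for open sets of data supported in a fixed ball. We do not prove this for systems. Our data are small in an arbitrarily strong weighted norm, but the radius of their support may be as large as $CT_\ve$. Slower waves, and coefficients depending on $u$ itself, are not treated.}

\vskip 0.2 true cm
Let us describe the proof of Theorem 1.2. We construct the solution backward from its singularity, and so avoid forward energy estimates near the shock. The leading term is a simple wave of the asymptotic system of John and H\"ormander (see \cite{H}). It solves Burgers' equation in the slow time $s=\ve\ln t$. Following Alinhac's idea of geometric blowup \cite{A1}, we unfold the singularity by a change of variables. However, we use no eikonal equation, because the eigenvalues of the system cross at the edge of the wave. Instead we substitute $q=X+sv_1$, where $q$ is the linear phase and $v_1$ is one component of the unknown. After this substitution the linearized profile equations are triangular, and their only nontrivial block stays hyperbolic across the blowup time with respect to a tilted time function. This gives solutions up to errors $O(t^{-K})$, uniformly in $\ve$, from $t=1$ to the blowup time. A formal Goursat problem then makes the error vanish to infinite order at the blowup point. Such an error is small enough to be removed by backward energy estimates with polynomial losses. Solving backward from a singular time is a device familiar from Merle \cite{Me}; for quasilinear waves constructed backward from asymptotic profiles, see Yu \cite{Y}.

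Section 2 contains a uniqueness lemma, the verification of (G) for variational systems, and the linear geometric optics. In \S 3 we derive the blowup system and solve it to any order in $t^{-1}$. In \S 4 we correct the solution at the blowup point. The weighted backward energy estimates are proved in \S 5, and the two theorems in \S 6.

\vskip 0.2 true cm
The following notation is used. Indices $i,j$ run from $0$ to $3$ and $\al,\be$ from $1$ to $3$; $\g$ is a multi-index and $\nabla$ is the spatial gradient. Constants $C$ are independent of $\ve$, but may depend on the orders of approximation and on the number $R$ of \S 3. The constants $c_0,C_0$ depend only on the system and on the fixed profile $f$ of \S 3. The symbol $o(1)$ refers to $\ve\to0$. Since (1.1) is autonomous, in \S 2--\S 5 we take the initial time to be $t=1$.

\head{\S 2. Preliminaries}

For any $C^2$ function $u$, the vector $\bu=\p u=(\bu_0,\dots,\bu_3)$ satisfies
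$$A^0(\bu)\p_t\bu+\sum_\al A^\al(\bu)\p_\al\bu=(-\mathcal P(u),0),\eqno{(2.1)}$$
where
$$A^0=\begin{pmatrix}-g^{00}&0\\0&(g^{\be\be'})_{\be,\be'}\end{pmatrix},\qquad
A^\al=-\begin{pmatrix}g^{0\al}+g^{\al0}&(g^{\al\be'})_{\be'}\\(g^{\be\al})_\be&0\end{pmatrix}.$$
These matrices are symmetric, and by (1.3), $A^0>0$ for $|\bu|\le\dl_1$ with some $\dl_1>0$. At $\bu=0$ the nonzero eigenvalues of $(A^0)^{-1}\sum\xi_\al A^\al$ are the two square roots of each eigenvalue of $\mathcal A(\xi)$. Hence there is a constant $C_*$ with
$$\sum_\al\xi_\al A^\al(\bu)\le(\la(\xi)+C_*|\bu|)A^0(\bu)\qquad\text{for }|\xi|\le2,\ |\bu|\le\dl_1.\eqno{(2.2)}$$
Let $c_1$ be the maximum of $\la(\xi)+C_*\dl_1$ over $|\xi|=1$.

\vskip 0.2 true cm
{\bf Lemma 2.1.} {\it Let $0<|\xi|\le2$, let $\kappa(t)\ge0$ be continuous, and set
$$\mathcal C=\Big\{1\le t<T,\quad|x-x_*|\le c_1(T-t),\quad\xi\cdot x-\la(\xi)t\ge-R+\int_1^t\kappa\Big\}.\eqno{(2.3)}$$
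Let $u$ be smooth, with $\mathcal P(u)=0$ and $|\p u|\le\min\{\dl_1,\kappa/C_*\}$ in $\mathcal C$. If $\tilde u$ is a $C^2$ solution on $[1,T]\times\R^3$ with the same Cauchy data on $\mathcal C\cap\{t=1\}$, then $\p\tilde u=\p u$ in $\mathcal C$.}

{\bf Proof.} We have $\sum g^{ij}(\p u)\p^2_{ij}(\tilde u-u)=\sum(g^{ij}(\p u)-g^{ij}(\p\tilde u))\p^2_{ij}\tilde u$. So the difference ${\bf d}=\p\tilde u-\p u$ satisfies $A^0(\bu)\p_t{\bf d}+\sum A^\al(\bu)\p_\al{\bf d}=O(|{\bf d}|)$ in $\mathcal C\cap\{t\le T'\}$, for each $T'<T$. By (2.2), the energy flux through the lateral boundary of $\mathcal C$ is outgoing. Gronwall's inequality gives ${\bf d}=0$.\qed

The next lemma is the only place in the blowup argument where the variational structure is used.

\vskip 0.2 true cm
{\bf Lemma 2.2.} {\it If (1.1) is variational and $\mathcal L_3(\zeta\otimes h)\ne0$ for some regular $\xi$ and some $h\in\K(\xi)$, then (G) holds.}

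{\bf Proof.} Set $\Gamma(\xi,h)=-\mathcal L_3(\zeta\otimes h)$. This is a cubic form in $h$, and its Hessian in $h$ is $Q(\xi,h)$. For all $\xi$ in a small ball of regular points, the maximum $\Gamma_*(\xi)$ of $\Gamma(\xi,\cdot)$ on the unit sphere of $\K(\xi)$ is positive. At a maximum point $h$, the first and second order conditions and Euler's identity give
$$\Pi Q(\xi,h)h=6\Gamma_*h,\qquad h'\cdot Q(\xi,h)h'\le3\Gamma_*|h'|^2\quad\text{for }h'\in\K(\xi),\ h'\perp h.$$
Thus $h$ has the spectral property required in (G). It remains to choose $h$ smoothly. By the Tarski--Seidenberg theorem, the set of pairs $(\xi,h)$ with $h$ a maximum point is semialgebraic. A semialgebraic set with nonempty fibers over a ball has a semialgebraic section, and a semialgebraic map is smooth on a dense open set (see \cite{BCR}). This proves (G).\qed

From now on we assume (G). By a rotation and by homogeneity, we may suppose that the open set in (G) contains $(1,0,0)$. Set $\Lambda(\eta)=\la(1,\eta)$ for $\eta\in\R^2$. The function $\la$ is the maximum of the Euclidean norms $\xi\mapsto(h'\cdot\mathcal A(\xi)h')^{1/2}$ over unit vectors $h'$. Hence $\Lambda$ is convex, and at $\eta=0$ it is touched from below by a function with positive definite Hessian. So $\Lambda''(0)>0$, and $y=\nabla\Lambda(\eta)$ has a smooth inverse $\eta(y)$ near the closure of a small disc $Y$ centered at $y_0=\nabla\Lambda(0)$. We may assume $|\eta(y)|\le1$ there. With $x'=(x_2,x_3)$, define
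$$\psi(y)=\min_\eta\big(\Lambda(\eta)-y\cdot\eta\big),\qquad y=\f{x'}t,\qquad q=x_1-t\psi(y),\qquad\si=\ln t.\eqno{(2.4)}$$
The minimum is attained at $\eta(y)$, and $\nabla\psi=-\eta$. Therefore $\p q=(-\Lambda,1,\eta)=\zeta$, where $\xi=(1,\eta(y))$. Also, for any $y_*\in Y$ and $\xi_*=(1,\eta(y_*))$,
$$\xi_*\cdot x-\la(\xi_*)t\le q\quad\text{for }y\in Y,\qquad\text{with equality at }y=y_*.\eqno{(2.5)}$$
We regard $\Lambda,\zeta,\K,\Pi,h$ as functions of $y$.

Let $P(\zeta)=\sum c^{ij}\zeta_i\zeta_j$. At $\zeta=\p q$ this matrix is symmetric with kernel $\K$. In the next lemma, subscripts on $P$, $p$ and $\Pi$ denote derivatives in $\zeta$, and repeated indices are summed. The computation is the classical one of geometric optics \cite{La}.

\vskip 0.2 true cm
{\bf Lemma 2.3.} {\it For $V=V(\si,y)$ define
$$\mathcal TV=t^2\Big(P_j(\p q)\p_j+\f12P_{ij}\,\p^2_{ij}q\Big)(t^{-1}V).$$
Then $\mathcal T$ is a first order operator in $(\si,y)$ whose coefficients depend only on $y$. If $V=\Pi V$, then $\Pi\mathcal TV=2\Lambda\p_\si V$.}

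{\bf Proof.} The first statement follows from (2.4). Let $p(\zeta)=\la(\xi)^2-\zeta_0^2$, so that $P\Pi=p\Pi$. Differentiate this identity once and twice, and multiply on the left by $\Pi$. At points where $p=0$ we get
$$\Pi P_j\Pi=p_j\Pi,\qquad\Pi(P_{ij}\Pi+P_i\Pi_j+P_j\Pi_i)=p_{ij}\Pi+p_i\Pi\Pi_j+p_j\Pi\Pi_i.$$
For $Z=t^{-1}V$ we have $\p_jZ=\Pi\p_jZ+\Pi_i\,(\p^2_{ij}q)Z$. Moreover $p_j\p^2_{ij}q=\p_i[p(\p q)]=0$. It follows that
$$t^{-2}\Pi\mathcal TV=\Pi\,p_j\p_jZ+\f12\p_j[p_j(\p q)]\,Z.$$
The vector field $p_j(\p q)\p_j$ has components $2\Lambda(1,\psi(y),y)$, so it equals $2\Lambda\p_t$ in the coordinates $(t,q,y)$. Since $dt\,dx=t^2dt\,dq\,dy$, its divergence is $4\Lambda/t$. Thus the right hand side is $2\Lambda(\p_tZ+Z/t)=2\Lambda t^{-2}\p_\si V$.\qed

Rescale $h$ so that its eigenvalue in (G) is $2\Lambda$. Choose a smooth orthogonal basis $E(y)=(E_1,\dots,E_k)$ of $\K$ with $E_1=h$ and all $|E_l|=|h|$, and a smooth basis $E^\perp(y)$ of $\K^\perp$. For $v=(v_1,v')\in\R\times\R^{k-1}$, let $B(v)$ be the matrix of $(2\Lambda)^{-1}\Pi Q(\xi,Ev)|_\K$ in the basis $E$. It is symmetric and linear in $v$. Condition (G) says that
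$$B((1,0))=\begin{pmatrix}1&0\\0&I-G(y)\end{pmatrix},\qquad G=G^T>0.\eqno{(2.6)}$$
Below, the block $v'$ is absent if $k=1$, and the block $z$ is absent if $k=m$.

\head{\S 3. The blowup system and its approximate solutions}

We look for $u=\ve t^{-1}U(\si,q,y)$. Let $a,b$ range over $\si$ and the two components of $y$, and put $V=U_q$ and $\Psi_a=\p_aU$. By (2.4),
$$\p_iu=\f\ve t\Big(\zeta_iV+\f1tL_i\Big),\qquad\p^2_{ij}u=\f\ve t\Big(\zeta_i\zeta_jV_q+\f1tL_{ij}+\f1{t^2}L'_{ij}\Big).\eqno{(3.1)}$$
Here $L_i$, $L_{ij}$, $L'_{ij}$ are linear combinations, with coefficients smooth in $y$, of $(U,\Psi)$, of $(V,\p_aV)$ and of $(U,\Psi,\p_b\Psi_a)$ respectively. Consequently
$$\ve^{-1}t^2\mathcal P(u)=tP(\zeta)V_q+\mathcal TV+\ve Q(\xi,V)V_q+t^{-1}\mathcal R_0,\eqno{(3.2)}$$
where $\mathcal R_0$ is affine in $(V_q,\p_aV,\p_b\Psi_a)$, with coefficients smooth in $(\ve,t^{-1},y,U,V,\Psi)$.

Now substitute $q=\phi(\si,X,y)$, and regard $U,V,\Psi$ as functions of $(\si,X,y)$. In the new variables,
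$$U_X=V\phi_X,\qquad\Psi_a=U_a-V\phi_a,\qquad\p_X\Psi_a=\phi_XV_a-\phi_aV_X,\eqno{(3.3)}$$
and the old operators $\phi_X\p_q$ and $\phi_X\p_a$ become $\p_X$ and $\phi_X\p_a-\phi_a\p_X$. Multiply (3.2) by $\phi_X$ and eliminate $\p_X\Psi_a$ by (3.3). With the invertible matrix $M(y)=(2\Lambda E,\,P(\zeta)E^\perp)$ we obtain
$$\phi_X\ve^{-1}t^2\mathcal P(u)=M(y)\,\E(\phi,U,V).\eqno{(3.4)}$$
The expression $\E$ is a smooth function of $(\phi,U,V)$ and their derivatives of order at most two, and contains no division by $\phi_X$. It therefore makes sense whatever the sign of $\phi_X$.

Let $s=\ve\si$ and $\D=(\p_\si,\p_X,\p_y)$. We take as unknown $w=(v,z)\in\R^k\times\R^{m-k}$, and set
$$\phi=X+sv_1,\qquad V=Ev+t^{-1}E^\perp z.\eqno{(3.5)}$$
By Lemma 2.3,
$$\E=\big(\ve\mathcal F[v],\ z_X+\mathcal G[v]\big)+t^{-1}\mathcal R,\qquad\mathcal F[v]=\phi_Xv_s+(B(v)-\phi_s)v_X.\eqno{(3.6)}$$
Both $\ve\mathcal F[v]$ and $\mathcal G[v]$ are polynomials in $(\ve,s,v,\D v)$ with coefficients smooth in $y$. The remainder has the form
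$$\mathcal R=\mathcal R_1+\phi_X\sum_{a,b}\mathcal R^{ab}\,\p_b\Psi_a,\eqno{(3.7)}$$
where $\mathcal R_1$ and $\mathcal R^{ab}$ are smooth functions of $(\ve,s,t^{-1},y,U,\Psi,w,\D w)$.

Fix $f(X,y)=f_1(X)f_2(y)$ as follows. The function $f_1\in C_0^\infty((-1,1))$ is nonnegative, and $f_1'$ attains its minimum $-1$ at a single point $X_0$, nondegenerately. The function $f_2\in C_0^\infty(Y)$ is nonnegative and attains its maximum $1$ only at $y_0$, nondegenerately. By (2.6),
$$v^0=(f,0)\quad\text{satisfies}\quad\mathcal F[v^0]=0.\eqno{(3.8)}$$
In the variable $q$, this is a simple wave of the asymptotic system $v_s+B(v)v_q=0$. Its Jacobian is $\mu=1+sf_X$. For $0\le s\le1$ the function $\mu$ vanishes only at $\pt_0=(1,X_0,y_0)$. Since $f\ge0$ and $f_X(X_0,y_0)\ne0$, we have $f(X_0,y_0)>0$. Hence there is $\dl_0\in(0,1/4)$ such that
$$\mu I+fG>0\qquad\text{for }-\dl_0\le s\le1+2\dl_0.\eqno{(3.9)}$$

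Let $R\ge2$ be a number, to be fixed in \S 6, and let
$$\Omega=\{0\le s\le1+\dl_0,\ -R-3\le X\le2,\ y\in\overline Y\}.$$
A function is called {\it admissible} if it vanishes when $X\ge1$ and when $y\notin{\rm supp}\,f_2$. Put $\rho=\min\{t,e^{1/\ve}\}$, and note that $t^{4/5}\le\rho\le t$ in $\Omega$. For $\nu\ge0$, let $S^{-\nu}$ be the set of families, indexed by $\ve$, of smooth admissible functions on $\Omega$ such that
$$|\D^\g F|\le C_\g\rho^{-\nu}\qquad\text{for all }\g.$$

In this section $U$ is defined by $U=-\int_X^2V\phi_X\,dX$, and we write $\E[w]$ and $\mathcal R[w]$. If $w,\tilde w\in S^0$ and $w-\tilde w\in S^{-\nu}$, then $\mathcal R[w]\in S^0$ and $\mathcal R[w]-\mathcal R[\tilde w]\in S^{-\nu}$. Let $z^0=\int_X^2\mathcal G[v^0]\,dX$ and $w^0=(v^0,z^0)$. Then $\E[w^0]\in S^{-1}$.

Let $\mathsf L$ be the linearization at $w^0$ of the first term in (3.6). From (2.6) and $\mu-sf_X=1$ we find
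\begin{equation}
\mathsf L\dot w=
\begin{pmatrix}
\ve\,(\p_s\dot v_1+f_Xb_1\dot v')\\
\ve\,(\mu\p_s\dot v'-fG\p_X\dot v'+f_Xb_2\dot v')\\
\p_X\dot z+\mathcal G'[v^0]\dot v
\end{pmatrix},\tag{3.10}
\end{equation}
with matrices $b_1,b_2$ smooth in $y$. The choice $\phi=X+sv_1$ has removed the factor $\mu$ from the first line.

\vskip 0.2 true cm
{\bf Lemma 3.1.} {\it If $0<\nu'<\nu$ and $F\in S^{-\nu}$, then there is $\dot w\in S^{-\nu'}$ with $\mathsf L\dot w=F$ in $\Omega$.}

{\bf Proof.} The third line is solved by integration from $X=2$, so we consider only the first two. Choose $\dl\in(0,1/4)$ with $\nu'<(1-2\dl)\nu$. By a partition of unity in $s$, it suffices to treat two cases.

\vskip 0.1 true cm
{\bf Case A. $F$ is supported in $s\le1-\dl$.}

Here $\mu\ge\dl$, so the second line is a symmetric hyperbolic system with time variable $\si$. It needs no boundary condition, because $f=0$ for $|X|\ge1$. Solve it backward from $s=1-\dl$ with zero data. Apart from the coefficient of $\p_\si$, all its coefficients are $O(\ve)$, and $\p_\si\mu=O(\ve)$. The $\si$-interval has length at most $1/\ve$. So the energy estimate in $H^n_{X,y}$ gives, for every $n$,
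$$\|\dot v'(\si)\|_{H^n}\le C\int_\si^{(1-\dl)/\ve}\|F(\si')\|_{H^n}\,d\si'\le Ce^{-\nu\si}.$$
The $\si$-derivatives are estimated from the equation. Then $\dot v_1$ is found by backward integration in $\si$, and obeys the same bounds. Extending by zero to $s\ge1-\dl$, we get $\dot v\in S^{-\nu}$.

\vskip 0.1 true cm
{\bf Case B. $F$ is supported in $s\ge1-2\dl$.}

We use the variables $(s,X,y)$, in which the first two lines of $\ve^{-1}\mathsf L$ do not depend on $\ve$. For every $n$,
$$\|\ve^{-1}F\|_{C^n}\le C\ve^{-n-1}e^{-(1-2\dl)\nu/\ve}\le Ce^{-\nu'/\ve}.$$
Extend $F$ to an admissible function with compact support in $(s,X)\in\R^2$, keeping these bounds. In $\mu$, replace $s$ by a smooth function of $s$ which equals $s$ on $[0,1+\dl_0]$ and takes values in $[-\dl_0,1+2\dl_0]$. In the variables $(\tau,X)$ with $\tau=s-X$, the principal part of the second line is
$$(\mu I+fG)\p_\tau-fG\p_X.$$
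By (3.9) it is symmetric hyperbolic with time variable $\tau$, also where $\mu\le0$. Take the solution $\dot v'$ which vanishes for large negative $\tau$, and find $\dot v_1$ by integration from $s=0$. All derivatives of $\dot v$ on $\Omega$ are $O(e^{-\nu'/\ve})$, hence $O(\rho^{-\nu'})$.

\vskip 0.1 true cm
In both cases the solution is admissible, since the equations reduce to $\p_s\dot v=0$ when $X\ge1$ or $y\notin{\rm supp}\,f_2$.\qed

{\bf Lemma 3.2.} {\it For every $\nu\ge1$ there is $w$ with $w-w^0\in S^{-3/4}$ and $\E[w]\in S^{-\nu}$.}

{\bf Proof.} For $\nu=1$ take $w=w^0$. Suppose that $w$ has been found for some $\nu\ge1$. Lemma 3.1 gives $\dot w\in S^{-\nu+1/4}\subset S^{-3/4}$ with $\mathsf L\dot w=-\E[w]$. Then $\E[w+\dot w]$ consists of two kinds of terms. The first is $t^{-1}(\mathcal R[w+\dot w]-\mathcal R[w])$, which lies in $S^{-\nu-3/4}$. Each of the other terms contains a factor $\D^\g\dot v$, and a further factor $\D^{\g'}\dot v$ or $\D^{\g'}(v-v^0)$. These lie in $S^{-\nu-1/2}$. Thus each step increases $\nu$ by $1/2$.\qed

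\head{\S 4. The correction at the blowup point}

In Lemmas 4.1 and 4.2 we use the variables $(s,X,y)$. Let $w$ be given by Lemma 3.2. On $s\ge1/2$, all derivatives of $w-w^0$ in these variables are $o(1)$, because $\ve^{-n}e^{-3/(8\ve)}\to0$.

\vskip 0.2 true cm
{\bf Lemma 4.1.} {\it For small $\ve$ there is a point $\pt_*=(s_*,X_*,y_*)=\pt_0+o(1)$ such that, in $\Omega_*=\Omega\cap\{s\le s_*\}$,}
$$\phi_X\ge c_0\big(s_*-s+\min\{1,|X-X_*|^2+|y-y_*|^2\}\big),\qquad\phi_X(\pt_*)=0.\eqno{(4.1)}$$

{\bf Proof.} Since $s\rho^{-3/4}\le C\ve$, we have $\phi_X=\mu+O(\ve)$ in $\Omega$. This gives the inequality for $s\le1/2$. It also shows that $\min_{X,y}\phi_X=1-s+O(\ve)$ has a zero $s_*=1+o(1)$. On the slice $s=s_*$, the function $\phi_X$ is $C^2$-close to $1+f_X$. So it has a single minimum point $(X_*,y_*)$, which is near $(X_0,y_0)$ and uniformly nondegenerate. This proves (4.1) for $s=s_*$. For $1/2\le s\le s_*$ we use $\p_s\p_Xv_1=o(1)$ to write
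$$\phi_X(s,X,y)=1-\f s{s_*}+\f s{s_*}\phi_X(s_*,X,y)+o(1)(s_*-s),$$
and (4.1) follows.\qed

Let $\hat\E$ be $\E$ with its first $k$ components divided by $\ve$. Given an integer $n_0\ge3$ and a number $n_1\ge1$, we can take $\nu$ in Lemma 3.2 so large that $\hat\E[w]=O(\dl)$ in $C^{n_0}$ near $\pt_*$, where $\dl=e^{-n_1/\ve}$.

\vskip 0.2 true cm
{\bf Lemma 4.2.} {\it For small $\ve$ there are formal power series $\hat w,\hat U$ at $\pt_*$ with the following properties. They satisfy $U_X=V\phi_X$ and $\E=0$, with $\phi$ and $V$ given by (3.5). The series $\hat v_1-v_1$ is divisible by $s-s_*$. The coefficients of order at most $n_0$ of $\hat w-w$ and $\hat U-U$ are $O(\dl)$.}

{\bf Proof.} We start from the Taylor series of $w$ and $U$, and remove the terms of degree $n=0,1,2,\dots$ from $\hat\E$ in turn. Suppose that those of degree less than $n$ have been removed. Add to $w$ a homogeneous polynomial $\dot w$ of degree $n+1$ such that
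$$\dot v_1\text{ is divisible by }s-s_*,\qquad\dot v'\text{ and }\dot z\text{ are divisible by }X-X_*.\eqno{(4.2)}$$
Let $\dot\phi,\dot V$ be the resulting changes in (3.5), and add to $U$ the series
$$\dot U=V\dot\phi+\int_{X_*}^X\big(\dot V(\phi_X+\dot\phi_X)-V_X\dot\phi\big)\,dX.$$
Then $U_X=V\phi_X$ is preserved, and by (4.2) so is $\phi_X(\pt_*)=0$. The integral has order at least $n+2$. Hence $\dot U$ has order at least $n+1$, and so has
$$\dot\Psi_a=\p_a(\dot U-V\dot\phi)+V_a\dot\phi-\dot V(\phi_a+\dot\phi_a).$$
In (3.7), $\p_b\dot\Psi_a$ is multiplied by a series which vanishes at $\pt_*$, so it contributes only terms of degree greater than $n$.

It follows that the terms of $\hat\E$ of degree less than $n$ remain zero. If $n\ge1$, the part of degree $n$ changes by $H\dot w$. Here $H$ is the first order operator with constant coefficients obtained by differentiating $\hat\E$ at $\pt_*$ with respect to the first derivatives of $w$, while $U$, $\Psi$ and $\p_b\Psi_a$ are held fixed. If $n=0$, the change is $H\dot w$ plus a uniformly smooth remainder of order $|\dot w|^2$. By (3.10) and $\mu(\pt_0)=0$,
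$$H\dot w=\big(\p_s\dot v_1,\ -f(X_0,y_0)G(y_0)\p_X\dot v',\ \p_X\dot z+H'\dot v\big)+H''\dot w.$$
The first order operator $H'$ has bounded coefficients, and $H''$ has coefficients $o(1)$. These bounds are uniform in $n$, because $H$ depends only on finitely many low order coefficients, which change by $O(\dl)$ in the first steps and are fixed afterwards.

Norm a homogeneous polynomial by the maximum of its top order partial derivatives. Then every first derivative is an operator of norm at most $1$. The map $\dot w\mapsto(\p_s\dot v_1,\p_X\dot v',\p_X\dot z)$ is an isometry from the space (4.2) onto the homogeneous polynomials of degree $n$. So the triangular operator $H-H''$ has an inverse bounded independently of $n$ and $\ve$. For small $\ve$ the same is true of $H$. This determines $\dot w$ for $n\ge1$, and for $n=0$ we use the contraction principle. Finally, by induction, each of the steps with $n\le n_0$ adds a polynomial of size $O(\dl)$, and changes the coefficients of $\hat\E$ of order at most $n_0$ by $O(\dl)$.\qed

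Let $U^0=-h\int_X^2f\mu\,dX$. This function is bounded independently of $R$.

\vskip 0.2 true cm
{\bf Proposition 4.3.} {\it Let $R\ge2$ and $K\in\mathbb N$. For small $\ve$ there are $\pt_*=\pt_0+o(1)$ and $\phi,U,V\in C^\infty(\Omega_*)$ with the following properties. The functions $\phi-X$, $U$, $V$ are admissible, $U_X=V\phi_X$, and (4.1) holds. For $|\g|\le K$,
$$\ve^{-1}|\D^\g(\phi-X-sf)|+|\D^\g(V-fh)|+|\D^\g(U-U^0)|\le Ct^{-1/2},\eqno{(4.3)}$$
$$|\D^\g\E(\phi,U,V)|\le Ct^{-K}.\eqno{(4.4)}$$
Moreover, $\E(\phi,U,V)$ vanishes to infinite order at $\pt_*$.}

{\bf Proof.} Take $n_0=2K+7$, $n_1=2K+4$, and $\nu\ge2K$ large. The functions given by Lemma 3.2 have all the stated properties except the last one.

By Borel's lemma, we can add to $w$ and $U$ smooth functions supported near $\pt_*$, so that the Taylor series become $\hat w$ and $\hat U$. The added functions are sums of homogeneous polynomials times cutoffs. We use a fixed cutoff in degrees up to $n_0$ and rapidly shrinking ones in higher degrees, so that their $C^{n_0}$ norms are $O(\dl)$. The function added to $v_1$ vanishes on $s=s_*$. Let $\phi$ and $\tilde V$ be given by (3.5) with the new $w$. Then $\phi_X$ has changed by $O(\dl)|s-s_*|$, so (4.1) persists with a smaller $c_0$.

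The function $J=U_X-\tilde V\phi_X$ is supported near $\pt_*$, is $O(\dl)$ in $C^{n_0-1}$, and vanishes to infinite order at $\pt_*$. By (4.1), $\phi_X\ge c_0\,{\rm dist}(\cdot,\pt_*)^2$ in $\Omega_*$ near $\pt_*$. Therefore $J/\phi_X$ is smooth in $\Omega_*$ and vanishes to infinite order at $\pt_*$. By Taylor's formula it is $O(\dl)$ in $C^{K+2}$, since $n_0-3=2(K+2)$. Put $V=\tilde V+J/\phi_X$. Then $U_X=V\phi_X$, and $(\phi,U,V)$ has the Taylor series of Lemma 4.2. So $\E$ vanishes to infinite order at $\pt_*$.

Altogether we have changed $(\phi,U,V)$ by $O(\dl)$ in $C^{K+2}$. By (3.2), $\E$ has changed by $O(t\dl)$ in $C^K$. Since $t\le e^{2/\ve}$, the bounds (4.3) and (4.4) persist.\qed

\head{\S 5. Weighted energy estimates backward from the blowup time}

Take $\phi,U,V$ from Proposition 4.3, and set
$$T=e^{s_*/\ve},\qquad q_*=\phi(\pt_*),\qquad x_*=(q_*+T\psi(y_*),\,Ty_*).$$
For $1\le t<T$ the map $X\mapsto q=\phi$ is invertible by (4.1), and its range contains $[-R-2,2]$ by (4.3). So $U$ is a smooth function of $(\si,q,y)$ for $q\ge-R-2$; we extend it by zero to $q\ge2$ and to $y\notin Y$. Let $\chi_1(q)$ be smooth, equal to $1$ for $q\ge-R$ and to $0$ for $q\le-R-1$, with derivatives bounded independently of $R$. Let $\chi_2\in C_0^\infty(\R^3)$ equal $1$ on $|x|\le c_1$. Define
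$$u_{\rm a}=\ve t^{-1}\chi_1(q+1)U,\qquad F=\chi_1(q)\,\chi_2\Big(\f{x-x_*}{T-t}\Big)\,(g^{00}(\p u_{\rm a}))^{-1}\mathcal P(u_{\rm a}).$$
Both are supported in $|x|\le Ct$. All the losses below are powers of one weight,
$$\Theta(t)=\f{tT}{T-t}\ge t,\qquad\vt(t)=\f{\Theta'}\Theta=\f1t+\f1{T-t}=\f\Theta{t^2}.$$

{\bf Lemma 5.1.} {\it Let $n$ and $K_1$ be given. If $K$ is large enough and then $\ve$ is small enough, we have for $1\le t<T$}
\begin{align*}
|\p u_{\rm a}|&\le\ve t^{-1}(C_0+Ct^{-1/2}),\tag{5.1}\\
|\nabla^\g\p^2u_{\rm a}|&\le C_0\,\vt\,\Theta^{3|\g|}\qquad(|\g|\le n),\tag{5.2}\\
\|F(t)\|_{H^n}&\le C\ve\,\Theta^{-K_1}.\tag{5.3}
\end{align*}
{\it Once $K$ and $\ve$ are fixed, (5.2) and (5.3) hold for all $n$ and $K_1$, with constants depending on $n$, $K_1$ and $\ve$.}

{\bf Proof.} Let $d=s_*-s=\ve\ln(T/t)$. By (4.1), $\phi_X\ge c_0d$. By (3.1) and (4.3), the function $\ve^{-1}t\,\p u_{\rm a}$ has bounded $\D$-derivatives. Up to $O(t^{-1/2})$, together with these derivatives, it equals $\zeta\otimes(\chi_1fh+\chi_1'U^0)$, where $\chi_1$ is evaluated at $\phi+1$. This proves (5.1). Each $\p_i$ is $\phi_X^{-1}$ times a vector field in $(\si,X,y)$ whose coefficients have bounded derivatives. Hence
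$$|\p^2u_{\rm a}|\le\f\ve{td}(C_0+Ct^{-1/2}),\qquad|\nabla^\g\p^2u_{\rm a}|\le\f{C\ve}{td^{1+2|\g|}}.$$
If $s\le1/2$, then $d\ge1/3$, and both bounds are at most $C\ve/t\le\vt$. If $s\ge1/2$, then $t\ge e^{1/(2\ve)}$. The inequality $\ln(T/t)\ge1-t/T$ gives $\ve/(td)\le\vt$ and $1/d\le\Theta$. The constants $C$ are then absorbed by $t^{-1/2}$ or by one extra power of $\Theta$. This proves (5.2).

By (3.4), $|\nabla^\g F|\le C\ve\Theta^{2|\g|+1}\max_{|\g'|\le|\g|}|\D^{\g'}\E|$. The support of $F(t)$ has measure at most $C\Theta^3$. So it suffices to show, for a given $K_2$, that
$$|\D^\g\E|\le C\Theta^{-K_2}\qquad\text{on }{\rm supp}\,F,\quad|\g|\le n.\eqno{(5.4)}$$
If $T-t\ge1$, then $\Theta\le2t^2$, and (5.4) follows from (4.4). Now let $T-t\le1$. On the support of $F$ we have
$$|\si-\ln T|+|y-y_*|+|q-q_*|\le C(T-t).$$
Since $\D\phi$ is bounded, $|\phi(\ln T,X,y_*)-q_*|\le C(T-t)$. Integrating (4.1) in $X$, we obtain
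$$|X-X_*|\le C(T-t)^{1/3}.\eqno{(5.5)}$$
We apply Taylor's formula at $\pt_*$, where $\E$ vanishes to infinite order. With (4.4) it gives
$$|\D^\g\E|\le CT^{-K}(T-t)^{(K-n)/3}.$$
Since $\Theta\le T^2/(T-t)$, this implies (5.4) for $K\ge n+3K_2$.

For the last statement, repeat the argument with $\ve$ fixed, using that $\phi,U,V$ are smooth on the compact set $\Omega_*$ and that $\E$ vanishes to infinite order at $\pt_*$.\qed

We now remove the error $F$. It is essential that $C_0$ in (5.2) does not depend on $K$.

\vskip 0.2 true cm
{\bf Proposition 5.2.} {\it Let $n\ge3$. If $K$ is large enough and then $\ve$ is small enough, there is a smooth function $u$ on $[1,T)\times\R^3$, supported in $|x|\le CT$, such that
$$\mathcal P(u)=0\qquad\text{wherever }(g^{00}(\p u_{\rm a}))^{-1}\mathcal P(u_{\rm a})=F,\eqno{(5.6)}$$
and such that $W=\p(u-u_{\rm a})$ satisfies
$$\|W(t)\|_{H^n}+\|\langle x\rangle^nW(t)\|_{L^2}\le C\ve\,\Theta^{-2},\qquad u-u_{\rm a}=-\int_t^TW_0\,dt'.\eqno{(5.7)}$$}

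{\bf Proof.} Let $\bu_{\rm a}=\p u_{\rm a}$ and $\tilde A^\al=(A^0)^{-1}A^\al$. Consider
$$\p_tW+\sum_\al\tilde A^\al(\bu_{\rm a}+W)\p_\al W+\sum_\al H^\al\p_\al\bu_{\rm a}=(-F,0),\eqno{(5.8)}$$
where $H^\al=\tilde A^\al(\bu_{\rm a}+W)-\tilde A^\al(\bu_{\rm a})$. For $T'<T$, solve this symmetrizable hyperbolic system backward from $W(T')=0$. For the local theory and the Moser inequalities used below, see \cite[Chapter 2]{Ma}. We make the bootstrap assumption
$$\|W\|_{L^\infty}\le\dl_1/2,\qquad\|\nabla W\|_{L^\infty}\le\vt.\eqno{(5.9)}$$
By (5.2), (5.3) and (5.8), we then have $|\p(\bu_{\rm a}+W)|\le C_0'\vt$, with $C_0'$ independent of $K$. With $A^0=A^0(\bu_{\rm a}+W)$, define
$$\N^2=\sum_{|\g|\le n}\Theta^{-6|\g|}\int A^0\nabla^\g W\cdot\nabla^\g W\,dx+\int\Big(1+\f{|x|^2}{t^2}\Big)^nA^0W\cdot W\,dx.$$
We claim that
$$\Big|\f{d\N}{dt}\Big|\le\kappa_n\vt\,\N+C\|F\|_{H^n},\eqno{(5.10)}$$
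where $\kappa_n$ depends only on $n$, $C_0$ and the system.

The logarithmic derivatives of the weights in $\N$ are at most a multiple of $n\vt$, and the derivatives of $A^0$ and $A^\al$ are $O(\vt)$. The second weight is bounded on the support of $F$, and $|H^\al\p_\al\bu_{\rm a}|=O(\vt|W|)$. So only the terms created by $\nabla^\g$ need attention. In this paragraph $\lesssim$ allows a constant depending on $n$, $C_0$ and the system. By (5.2) and $\vt\le\Theta^3$, the derivatives of $\bu_{\rm a}$ in the rescaled variable $\Theta^3x$ are $\lesssim1$ up to order $n$. Moser's composition estimate in that variable gives
$$\Theta^{-3|\g|}\|\nabla^\g H^\al\|_{L^2}\lesssim\N,\qquad|\g|\le n.$$
Together with (5.2) and Leibniz' rule, this yields
$$\Theta^{-3|\g|}\Big(\|\nabla^\g(H^\al\p_\al\bu_{\rm a})\|_{L^2}+\|[\nabla^\g,\tilde A^\al(\bu_{\rm a})]\p_\al W\|_{L^2}\Big)\lesssim\vt\,\N.$$
For the remaining commutator we use $\|\nabla H^\al\|_{L^\infty}\lesssim\vt$ and
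$$\|[\nabla^\g,H^\al]\p_\al W\|_{L^2}\lesssim\|\nabla H^\al\|_{L^\infty}\|\nabla^{|\g|}W\|_{L^2}+\|\nabla^{|\g|}H^\al\|_{L^2}\|\nabla W\|_{L^\infty}\lesssim\vt\,\Theta^{3|\g|}\N.$$
This proves (5.10).

Now choose $K_1\ge\kappa_n+3n+3$, and then $K$ as in Lemma 5.1. Since $\vt\Theta\ge1$, (5.10) and (5.3) give
$$\N(t)\le C\ve\int_t^{T'}\Big(\f{\Theta(t')}{\Theta(t)}\Big)^{\kappa_n}\vt(t')\Theta(t')^{1-K_1}\,dt'\le C\ve\,\Theta(t)^{1-K_1}.$$
This implies the bound in (5.7). By Sobolev's inequality it improves (5.9) for small $\ve$. Hence $W$ exists on $[1,T']$, and by finite propagation speed it is supported in $|x|\le CT$.

Keep $K$ and $\ve$ fixed, and let $n'>n$. The proof of (5.10) used only (5.9) as information on $W$. So (5.10) holds with $n'$ in place of $n$, with constants depending on $n'$ and $\ve$. By the last statement of Lemma 5.1, $\|F\|_{H^{n'}}$ decays faster than any power of $\Theta$. Therefore all derivatives of $W$ are bounded on compact subintervals of $[1,T)$, uniformly in $T'$. Letting $T'\to T$ along a subsequence, we obtain a smooth solution of (5.8) on $[1,T)$ which obeys the bound in (5.7).

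The last three block rows of (5.8) read $\p_tW_\al=\p_\al W_0$. So if $u$ is defined by the formula in (5.7), then $\p(u-u_{\rm a})=W$. By (2.1), the first block row is
$$(g^{00}(\p u))^{-1}\mathcal P(u)=(g^{00}(\p u_{\rm a}))^{-1}\mathcal P(u_{\rm a})-F,$$
which gives (5.6).\qed

\head{\S 6. The proofs of Theorems 1.1 and 1.2}

{\bf Proof of Theorem 1.2.} The last assertion is Lemma 2.2.

(a) Fix $R=2C_*C_0+2$. This is legitimate because $C_0$ does not depend on $R$. Given $N$, let $u$ be the function of Proposition 5.2 with $n=2N+3$, and let $(u_0,u_1)=(u,\p_tu)|_{t=1}\in C_0^\infty$.

At $t=1$ we have $\phi=X$, so $u_{\rm a}$ contributes at most $C\ve$ to $\|(u_0,u_1)\|_N$. For $u-u_{\rm a}$ we use (5.7), the bound $\int_1^T\Theta^{-2}dt\le1$, and the interpolation inequality
$$\|\langle x\rangle^N\nabla^\g\varphi\|_{L^2}^2\le C\|\langle x\rangle^{2N}\varphi\|_{L^2}\|\varphi\|_{H^{2N}},\qquad|\g|\le N.$$
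Thus $\|(u_0,u_1)\|_N\le C_N\ve$.

By (5.1) and (5.7), $C_*|\p u|\le\kappa(t)$, where $\kappa(t)=C_*\ve t^{-1}(C_0+Ct^{-1/2})$. For small $\ve$,
$$\int_1^T\kappa\,dt\le C_*(C_0s_*+2C\ve)\le R-2.$$
Let $\mathcal C$ be the set (2.3) with this $\kappa$ and with $\xi=\xi_*=(1,\eta(y_*))$. By (2.5), $q\ge-R$ at every point of $\mathcal C$ with $y\in Y$. So the cutoffs in the definition of $F$ equal $1$ on $\mathcal C\cap{\rm supp}\,u_{\rm a}$. By (5.6), $\mathcal P(u)=0$ in $\mathcal C$.

Since $q_*=X_0+f(X_0,y_0)+o(1)>-2$, the equality case of (2.5) shows that the segment $\{(t,x_*):1\le t<T\}$ lies in $\mathcal C$. As $t\to T$ along this segment, $(s,X,y)\to\pt_*$ by (5.5). Moreover
$$\p_1^2u=\f{\ve V_X}{t\,\phi_X}+\p_1W_1$$
there. The last term is bounded, $\phi_X(\pt_*)=0$, and $V_X(\pt_*)=-h(y_0)+o(1)\ne0$ by (4.3). Hence $|\p^2u(t,x_*)|\to\infty$. By Lemma 2.1, no $C^2$ solution with these data exists on $[1,T]\times\R^3$. Shifting time by one gives (a), with $T_\ve=T-1$ and $x_\ve=x_*$.

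(b) The argument just given applies to any data which agree with $(u_0,u_1)$ on the base of $\mathcal C$. This base is a compact subset of $\{\xi_*\cdot x\ge-R\}$, and $1\le|\xi_*|\le2$. Multiply $(u_0,u_1)$ by $\chi_1(\xi_*\cdot x)$, translate by a large fixed amount in the $x_1$ direction, and then take $\ve$ small. We obtain the following statement.

\vskip 0.1 true cm
{\it For every ball, every $N$ and every $\dl>0$, there are data $\Phi\in C_0^\infty$ with $\|\Phi\|_N\le\dl$ and a compact set $D$ such that ${\rm supp}\,\Phi$ and $D$ lie outside the ball, and all data equal to $\Phi$ on $D$ have finite lifespan.}
\vskip 0.1 true cm

Let $\Phi_0\in C_0^\infty$, $N$ and $\dl$ be given, and let $r_1,r_2,\dots$ enumerate the positive rationals. Choose $(\Phi_l,D_l)$ inductively outside a ball containing ${\rm supp}\,\Phi_0$ and all the earlier supports and sets $D$, and with $\|\Phi_l\|_{N+l}\le2^{-l}r_l\dl$. Then $\Phi=\Phi_0+\sum_{l\ge1}r_l^{-1}\Phi_l$ belongs to $\mathcal S$, and $\|\Phi-\Phi_0\|_N\le\dl$. Since $r_l\Phi=\Phi_l$ on $D_l$, each $r_l\Phi$ has finite lifespan. As $C_0^\infty$ is dense in $\mathcal S$, this proves (b).\qed

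{\bf Proof of Theorem 1.1.} For a single speed, $\la(\xi)=|\xi|$ and $\K=\R^m$, so every $\xi\ne0$ is regular. If (1.4) fails, Theorem 1.2 applies. Part (b) shows that (iii) fails and that the data with finite lifespan are dense. Part (a) gives the upper bound in (1.5). Clearly (ii) implies (iii).

It remains to prove that (i) implies (ii), and the lower bound in (1.5). These facts are classical \cite{C1,K,ST,JK}. We include a short argument which covers our class of systems and data. It uses Alinhac's ghost weight \cite{A3}.

We may assume that $g^{ij}=g^{ji}$. Let $Z$ denote the translations, rotations, Lorentz boosts and the scaling field. Let $r=|x|$, $\hat\o=(-1,x/r)$, and $\bar Z_i=\p_i+\hat\o_i\p_t$. Put
$${\sf a}=\sum_{|I|\le7}|\p Z^Iu|,\qquad{\sf b}=\sum_{|I|\le7}|\bar ZZ^Iu|,\qquad\N(t)=\|{\sf a}(t)\|_{L^2}.$$
For small data, $\N(0)\le C\|(u_0,u_1)\|_8$. We argue on a time interval on which $\N$ is small. The Klainerman--Sobolev inequality \cite{H} gives
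$$|\p Z^Ju|\le C\N(1+t+r)^{-1}(1+|r-t|)^{-1/2},\qquad|J|\le5.\eqno{(6.1)}$$
Integration from $r=\infty$ gives $|Z^Ju|\le C\N(1+t)^{-1/2}$ for $|J|\le5$. We use $|\bar Z\varphi|\le Cr^{-1}|Z\varphi|$ for $r\ge(1+t)/2$, and (6.1) for smaller $r$, to obtain
$$|\bar ZZ^Ju|\le C\N(1+t)^{-3/2},\qquad|J|\le4.\eqno{(6.2)}$$

Assume (1.4). Commuting $Z^I$ with the equation expresses $\sum g^{ij}(\p u)\p^2_{ij}Z^Iu$ as a sum of cubic terms and of null forms in $\p Z^Ju$ and $\p^2Z^Lu$, with $|J|+|L|\le|I|$ and $|L|<|I|$; see \cite[Lemma 6.6.5]{H}. The cubic terms have $L^2$ norm at most $C(1+t)^{-2}\N^3$. Multiply by $e^{\varpi(r-t)}\p_tZ^Iu$, where $\varpi$ is bounded and $\varpi'(\varrho)=(1+|\varrho|)^{-3/2}$, and sum over $|I|\le7$. The weight produces a coercive term comparable to $\int\varpi'{\sf b}^2dx$.

In each remaining trilinear term, substitute $\p_i=\bar Z_i-\hat\o_i\p_t$. The part containing no $\bar Z$ vanishes by (1.4). By (6.1) and (6.2), the rest is bounded by
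$$C\N(1+t)^{-3/2}{\sf a}^2+C\N(1+t+r)^{-1}(1+|r-t|)^{-1/2}{\sf a}{\sf b}.$$
The second term is at most $C\N\varpi'{\sf b}^2+C\N(1+t)^{-3/2}{\sf a}^2$, and the first part of this is absorbed by the coercive term. Thus an energy $\tilde\N$ equivalent to $\N$ satisfies $\tilde\N'\le C(1+t)^{-3/2}\tilde\N^2$. This gives (ii) with $N=8$.

Without (1.4), the same computation with no weight gives $\tilde\N'\le C(1+t)^{-1}\tilde\N^2$. This yields the lower bound in (1.5), and completes the proof.\qed

\end{document}
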